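# Limit set of branching random walks on hyperbolic groups under a first moment condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a symmetric probability on a nonelementary hyperbolic group, with generating support and spectral radius $\rho$. Let $H(\lambda)$ be the growth rate over spheres of its Green function with weight $\lambda$. For $\mu$ with superexponential tails, Sidoravicius, Wang and Xiang proved that a branching random walk with mean offspring $\lambda<\rho^{-1}$ has a trace of growth rate $H(\lambda)$ and a limit set of dimension $\log_aH(\lambda)$, where $a$ is the visual parameter. They also proved that
$$H(\rho^{-1})-H(\lambda)\sim C\sqrt{\rho^{-1}-\lambda}.$$
We prove all of this assuming only that $\mu$ has a finite first moment, and we include the critical case $\lambda=\rho^{-1}$. No moment of order less than $1/2$ suffices for the square root law. We also compute the growth rate of the trace with neither a moment nor a symmetry assumption. Ancona's inequalities are false in our setting, and we replace them by an exact factorization of the Green function through a summable kernel. The same tool extends Gouëzel's local limit theorem to measures with a finite first moment.

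## 1. Introduction and main results

Let $\Gamma$ be a nonelementary hyperbolic group with identity $e$ and word metric $d$. Put $|x|=d(e,x)$, let $B_n$ and $\mathbb S_n$ be the ball and the sphere of radius $n$ about $e$, and let $v=\lim\frac1n\log|\mathbb S_n|$. Fix a probability $\mu$ on $\Gamma$ which is *admissible*, meaning that its support generates $\Gamma$ as a semigroup. Fix also a probability $\nu$ on $\{1,2,\dots\}$ with finite mean $\lambda$.

The branching random walk $\mathrm{BRW}(\Gamma,\nu,\mu)$ starts from one particle at $e$. In each generation, a particle at $x$ is replaced by a $\nu$-distributed number of children, each placed according to $P(x,y)=\mu(x^{-1}y)$. All these choices are independent.

Let $\rho=\limsup P^n(e,e)^{1/n}<1$ and $R=\rho^{-1}$. The process is transient exactly when $\lambda\le R$ [BP, GM]. We study its *trace* $\mathcal P$, the set of visited sites, through the numbers $M_n=|\mathcal P\cap\mathbb S_n|$ and the *limit set* $\Lambda=\overline{\mathcal P}\cap\partial\Gamma$. The boundary $\partial\Gamma$ carries a visual metric $d_a$ with parameter $a>1$. For $1\le r\le R$ set
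$$G_r(x,y)=\sum_{n\ge0}r^nP^n(x,y),\qquad H(r)=\limsup_{n\to\infty}\Big(\sum_{x\in\mathbb S_n}G_r(e,x)\Big)^{1/n}.$$

Hueter and Lalley [HL] determined the size of $\mathcal P$ and $\Lambda$ on regular trees, and Candellero, Gilch and Müller [CGM] studied free products. For hyperbolic groups the following is known.

**Theorem A** (Sidoravicius, Wang and Xiang [SWX]). *Suppose that $\mu$ is symmetric and that $\sum_x\mathrm e^{t|x|}\mu(x)<\infty$ for every $t>0$. Then almost surely $\limsup M_n^{1/n}=H(\lambda)$ if $\lambda\le R$, and $\dim_H\Lambda=\log_aH(\lambda)$ if $\lambda<R$. The function $H$ is continuous, strictly increasing and at most $\mathrm e^{v/2}$, and $H(R)-H(\lambda)\sim C\sqrt{R-\lambda}$.*

The dimension formula at $\lambda=R$ was conjectured in [SWX]. Dussaule, Wang and Yang [DWY1] proved it for finitely supported symmetric $\mu$. For such $\mu$ they also extended the growth and dimension formulas to relatively hyperbolic groups.

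Both papers rest on Ancona's inequalities, which on a hyperbolic group read $G_r(x,z)\le CG_r(x,y)G_r(y,z)$ for $y$ on a geodesic from $x$ to $z$ [An, GL, G1, G2]. The tail assumption is the natural limit of that method. Indeed, Gouëzel [G2, §3] constructed symmetric measures with exponential tails for which the inequalities fail, and others with pathological Martin boundaries. We show that the conclusions nevertheless hold far beyond that limit.

Our first result needs no assumption on $\mu$ other than admissibility. Define
$$\bar H(r)=\limsup_{n\to\infty}\Big(\sum_{x\in\mathbb S_n}\min\{1,G_r(e,x)\}\Big)^{1/n}.$$

**Theorem 1.1.** *Let $\mu$ be admissible and $\lambda\in(1,R]$. Almost surely,*
$$\lim_{n\to\infty}M_n^{1/n}=\bar H(\lambda)\qquad\text{and}\qquad\dim_H\Lambda\ge\log_a\bar H(\lambda).$$
*If $\mu$ is symmetric, then $\bar H=H$. In that case $H$ is continuous and strictly increasing on $[1,R]$, with $H(1)=1$ and $H(R)\le\mathrm e^{v/2}$.*

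The main result holds under the condition

**(FM)** $\mu$ is admissible and symmetric, and $\sum_x|x|\mu(x)<\infty$.

**Theorem 1.2.** *Assume (FM).*

*(i) For every $\lambda\in[1,R]$, the Hausdorff and box dimensions of $(\Lambda,d_a)$ are almost surely equal to $\log_aH(\lambda)$.*

*(ii) There is $C>0$ such that $H(R)-H(\lambda)\sim C\sqrt{R-\lambda}$ as $\lambda\uparrow R$.*

In particular, the conjecture of [SWX] holds in its full generality. The proof also gives the following theorem, which Gouëzel proved for finite support [G1] and for superexponential tails [G2].

**Theorem 1.3.** *Assume (FM). For all $x,y\in\Gamma$ there is $C_{x,y}>0$ such that $P^n(x,y)\sim C_{x,y}\,\rho^nn^{-3/2}$ along the integers $n$ with $P^n(x,y)>0$.*

**Remark 1.4.**

(i) Theorem 1.2(ii) needs some moment condition. For every $\alpha<1/2$ it fails for a symmetric measure with a finite moment of order $\alpha$ (Proposition 7.5). We do not know what happens for orders in $[1/2,1)$.

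(ii) Without symmetry, $\bar H$ cannot be replaced by $H$. Consider a nearest-neighbor walk on a free group which gives mass $1-\varepsilon$ to one generator. Then $\rho\le2\sqrt\varepsilon$ and $H(R)\ge(1-\varepsilon)R$, which exceeds $\mathrm e^v$ for small $\varepsilon$.

The proofs have three parts.

1. Property RD yields a Hardy inequality for $I-rP$, uniformly in $r<R$. In the spirit of Agmon's method [Ag], we turn it into an exponential moment for the number of jumps passing near a given point. Inclusion–exclusion then factorizes $G_r$ (§3). This is the main new step.
2. The factorization controls the Poincaré series of the Green function (§4) and the union of all geodesics from $e$ to the trace (§6.1). The lower bounds (§5, §6.2) use an embedded Galton–Watson process, a classical device. The truncation of its means at $1$ is akin to the work of Dekking and Grimmett [DG] on projections of random Cantor sets.
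3. As in [GL, G1], the exponent $1/2$ comes from a differential equation for $\sum_xG_r(e,x)^2$ (§7). Those papers and [SWX] use transfer operators with Hölder potentials, which are not available here. We use instead the uniqueness of certain measures of Patterson–Sullivan type, proved with Sullivan's shadows [S].

The letters $c$ and $C$ denote positive constants which may vary from one occurrence to the next.

## 2. Preliminaries

### 2.1. Hyperbolic groups

See [GH] for the standard facts used here. Write $(x|y)_w=\frac12[d(w,x)+d(w,y)-d(x,y)]$ and $(x|y)=(x|y)_e$. Fix an integer $\delta\ge1$ such that
$$(x|y)_w\ge\min\{(x|z)_w,(z|y)_w\}-\delta\qquad(x,y,z,w\in\Gamma).\tag{2.1}$$
Iteration gives
$$(y_0|y_k)\ge\min_{1\le i\le k}(y_{i-1}|y_i)-\delta\lceil\log_2k\rceil.\tag{2.2}$$
Every geodesic $[x,y]$ has a vertex within distance $(x|y)_w+4\delta$ of $w$.

Call $w$ a *$D$-center* of $(x,y,z)$ if $(x|y)_w$, $(y|z)_w$ and $(z|x)_w$ are at most $D$.

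**(C1)** *Every geodesic $[x,y]$ contains a $(\delta+1)$-center.* Indeed, at the vertex $w$ with $d(x,w)=\lfloor(y|z)_x\rfloor$, the products $(x|z)_w$ and $(y|z)_w$ differ by at most $1/2$. By (2.1), the smaller one is at most $\delta$.

**(C2)** *Two $D$-centers $w,w'$ satisfy $d(w,w')\le2D+2\delta$.* Indeed, $(t|w')_w+(t|w)_{w'}=d(w,w')$ for every $t$. After possibly exchanging $w$ and $w'$, two of the points $t\in\{x,y,z\}$ have $(t|w')_w\ge d(w,w')/2$. Now apply (2.1).

For some $b>1$, the compact space $\bar\Gamma=\Gamma\cup\partial\Gamma$ has a metric $\varrho$ with
$$c\,b^{-(x|y)}\le\varrho(x,y)\le C\,b^{-(x|y)}\qquad(x\ne y).\tag{2.3}$$
The action of $\Gamma$ on $\partial\Gamma$ is minimal. Fix $\varepsilon_0>0$ and three boundary points at mutual $\varrho$-distances greater than $4\varepsilon_0$. Let $U_1,U_2,U_3\subset\partial\Gamma$ be the open balls of radius $\varepsilon_0$ about them. The triangle inequality gives:

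**(C3)** *For any $x,y\in\bar\Gamma$, some $U_i$ consists of points at distance greater than $\varepsilon_0$ from both $x$ and $y$.*

If $\gamma$ is a path in a directed graph whose edges are labeled by generators, let $|\gamma|\ge0$ be its length and $\bar\gamma\in\Gamma$ the product of its labels.

**Lemma 2.1.** *There is a finite, strongly connected, labeled directed graph $\mathcal C$ with the following properties.*

*(a) Every path $\gamma$ satisfies $|\bar\gamma|=|\gamma|$.*

*(b) Distinct paths with the same initial vertex spell distinct elements of $\Gamma$.*

*(c) For some $K$, every element of $\Gamma$ lies in $B_K\bar\gamma B_K$ for some path $\gamma$.*

One takes a component of maximal growth of Cannon's automaton [Can]. Property (c) is [GMM, Lemma 4.6]; see also [CP, Lemma 2.15].

Let $V$ be the vertex set of $\mathcal C$, and let $\mathcal M$ be the set of elements spelled by closed paths at one fixed vertex. By strong connectivity, $\Gamma=B_{K'}\mathcal MB_{K'}$ for some $K'$. Word length is additive on the monoid $\mathcal M$. By (b), a product of $k$ elements of $\mathcal M\cap\mathbb S_N$ determines its factors.

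### 2.2. Random walks on hyperbolic groups

A *trajectory* is a sequence $\theta=(\theta_0,\dots,\theta_n)$ in $\Gamma$, with $n\ge0$. Its weight is $\mathrm{wt}_r(\theta)=\prod_irP(\theta_{i-1},\theta_i)$. Thus $G_r(x,y)$ is the total weight of the trajectories from $x$ to $y$.

Since $\Gamma$ is nonamenable, $g_*:=G_R(e,e)$ is finite [W, Theorem 7.8]. The quotient $F_r(x,y)=G_r(x,y)/G_r(e,e)$ is the weight of the trajectories from $x$ stopped at their first visit to $y$. Hence, for $1\le r\le R$,
$$G_r(x,z)\ge F_r(x,y)G_r(y,z)\ge g_*^{-1}G_r(x,y)G_r(y,z).\tag{2.4}$$
This gives *Harnack's inequality*: moving either argument of $G_r$ by a distance $k$ changes its value by a factor at most $C^k$. Likewise, if $h\ge0$ is *$R$-harmonic*, that is $h=RPh$, then
$$h(x)\ge g_*^{-1}G_R(x,y)h(y).\tag{2.5}$$

Suppose that $\mu$ is symmetric. Then $P$ is self-adjoint on the real space $\ell^2(\Gamma)$ and has norm $\rho$. For $r<R$, the operator $G_r=(I-rP)^{-1}$ is positive and commutes with the left translations $L_x$. Positivity, and a monotone limit at $r=R$, give $G_r(x,y)\le g_*$ for all $r\le R$. In particular $\bar H=H$.

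Hyperbolic groups have *property RD* [J, dlH]: there are $C$ and $\kappa$ such that
$$\Big\|\sum_xf(x)L_x\Big\|^2\le C(1+n)^\kappa\|f\|_2^2$$
whenever $f$ is supported in $B_n$. By duality,
$$\sum_{x\in B_n}\langle f,L_xh\rangle^2\le C(1+n)^\kappa\|f\|_2^2\|h\|_2^2\qquad(f,h\in\ell^2(\Gamma)).\tag{2.6}$$

### 2.3. Branching random walks on hyperbolic groups

The successive positions of the ancestors of a particle, followed by its own position, form its *ancestral trajectory*. Let $\mathcal E$ be a set of trajectories from $e$. By the many-to-one formula, the expected number of particles with ancestral trajectory in $\mathcal E$ is $\sum_{\theta\in\mathcal E}\mathrm{wt}_\lambda(\theta)$. In particular,
$$\mathbb P(x\in\mathcal P)\le\min\{1,G_\lambda(e,x)\}.\tag{2.7}$$

## 3. Factorization of Green functions

Throughout this section we assume (FM).

**Theorem 3.1.** *For every integer $D\ge0$ there are kernels $\beta_D\ge0$ and $\Pi_r$, $r\in[1,R]$, on $\Gamma\times\Gamma$ with the following properties. Each $\Pi_r(p,q)$ is continuous in $r$, and*
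$$|\Pi_r|\le\beta_D,\qquad\sum_{p,q}\beta_D(p,q)\le C^{1+D},$$
*with $C$ independent of $D$. Whenever $(x|y)_w\le D$,*
$$G_r(x,y)=\sum_{p,q\in\Gamma}G_r(x,wp)\,\Pi_r(p,q)\,G_r(wq,y).\tag{3.1}$$

We prepare the proof with three lemmas. The first is a Hardy inequality, which is uniform under right translation of the ball.

**Lemma 3.2.** *For $1\le r<R$, $n\ge0$, $y\in\Gamma$ and $f\in\ell^2(\Gamma)$,*
$$\sum_{z\in B_n}f(zy)^2\le C(1+n)^\kappa\langle f,(I-rP)f\rangle.$$

*Proof.* We have $f(zy)=\langle G_r^{-1/2}f,\,L_zG_r^{1/2}\delta_y\rangle$ and $\|G_r^{1/2}\delta_y\|_2^2\le g_*$. Apply (2.6). ∎

For an integer $j\ge0$, call $(x,y)$ a *$j$-step* if $(x|y)\le j$. Let $N_j(\theta)$ be the number of $j$-steps of a trajectory $\theta$. Put $P_j(x,y)=P(x,y)\mathbf 1_{\{(x|y)\le j\}}$.

**Lemma 3.3.** *We have $\sum_{x,y}P_j(x,y)\le C^{1+j}$. Moreover, there is $c_0\in(0,1)$ such that, with $t_j=c_0(1+j)^{-\kappa}$,*
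$$\sum_{\theta:\,x\to y}\mathrm{wt}_R(\theta)\,(1+t_j)^{N_j(\theta)}\le2g_*\qquad(x,y\in\Gamma,\ j\ge0).\tag{3.2}$$

*Proof.* For each $g\in\Gamma$ fix a geodesic $e=g_0,g_1,\dots,g_{|g|}=g$. If $(x,xg)$ is a $j$-step, then $xg_i\in B_{j+4\delta}$ for some $i$. Therefore, for every $\phi\ge0$ on $\Gamma\times\Gamma$,
$$\sum_{x,y}P_j(x,y)\phi(x,y)\le\sum_g\mu(g)\sum_{i=0}^{|g|}\ \sum_{z\in B_{j+4\delta}}\phi(zg_i^{-1},zg_i^{-1}g).$$
Since $\mu$ has a finite first moment, the choice $\phi=1$ gives the first claim. The choice $\phi(x,y)=|f(x)f(y)|$, with Cauchy–Schwarz and Lemma 3.2, gives
$$\langle f,P_jf\rangle\le C(1+j)^\kappa\langle f,(I-rP)f\rangle\qquad(1\le r<R).$$

So for small $c_0$, independent of $r$ and $j$, the operator $Q=r(P+t_jP_j)$ satisfies
$$I-Q\ge\tfrac12(I-rP)\ge\tfrac12(1-r\rho)I.$$
As $Q$ is symmetric with nonnegative entries, its norm is the top of its spectrum. Hence $\|Q\|<1$, and $0\le\sum_nQ^n=(I-Q)^{-1}\le2G_r$ as operators. The diagonal entries of $\sum_nQ^n$, and therefore all its entries, are at most $2g_*$. This is (3.2) with $r$ in place of $R$. Let $r\uparrow R$. ∎

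Now fix $D$ and put $T_j=\lceil\varepsilon b^{j/2-D}\rceil$. The constant $\varepsilon\in(0,1)$ is chosen in the next proof and does not depend on $D$. Note that $T_D=1$. Call a trajectory *central* if $N_j\ge T_j$ for some $j$, or if it has length zero and lies in $B_D$.

**Lemma 3.4.** *A trajectory containing a central subtrajectory is central. If $(x|y)\le D$, every trajectory from $x$ to $y$ is central.*

*Proof.* A step with an endpoint in $B_D$ is a $D$-step, so every trajectory meeting $B_D$ is central. This gives the first claim, and the second when $x=y$.

If $x\ne y$, then (2.3) and the triangle inequality give
$$c\,b^{-D}\le\varrho(x,y)\le\sum_i\varrho(\theta_{i-1},\theta_i)\le C\sum_{j\ge0}N_j(\theta)b^{-j}.$$
If $\theta$ is not central, then $N_j(\theta)<\varepsilon b^{j/2-D}$ for all $j$. The right side is then at most $C\varepsilon b^{-D}/(1-b^{-1/2})$. For small $\varepsilon$ this is impossible. ∎

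*Proof of Theorem 3.1.* By invariance we may take $w=e$. Let $\theta$ have length $n$. Let $J(i,k)$ be the indicator that $(\theta_i,\dots,\theta_k)$ is central, with $J(i,k)=0$ for $i>k$. Put
$$\Delta(\theta)=[J(0,n)-J(1,n)]-[J(0,n-1)-J(1,n-1)].$$
Both brackets lie in $\{0,1\}$, so $|\Delta|\le1$. Telescoping in both indices gives
$$\mathbf 1_{\{\theta\text{ central}\}}=\sum_{0\le i\le k\le n}\Delta(\theta_i,\dots,\theta_k).\tag{3.3}$$
Define
$$\Pi_r(p,q)=\sum_{\theta:\,p\to q}\Delta(\theta)\,\mathrm{wt}_r(\theta),\qquad\beta_D(p,q)=\sum_{\theta:\,p\to q}|\Delta(\theta)|\,\mathrm{wt}_R(\theta).\tag{3.4}$$

Suppose for the moment that $\beta_D$ is summable. Then $\Pi_r(p,q)$ is continuous by dominated convergence. Multiply (3.3) by $\mathrm{wt}_r(\theta)$ and sum over the trajectories from $x$ to $y$. By Lemma 3.4 this gives (3.1). The sums converge absolutely because $G_r\le g_*$.

It remains to bound the mass of $\beta_D$. Let $n\ge1$ and $\Delta(\theta)\ne0$. We claim that *for some $i$, the first step of $\theta$ is an $i$-step and $N_i(\theta)\ge T_i$.* Indeed, $J(0,k)=1$ and $J(1,k)=0$ for some $k\in\{n-1,n\}$. If $k\ge1$, deleting the first step of $(\theta_0,\dots,\theta_k)$ brings some $N_i$ below $T_i$, which proves the claim. If $k=0$, then $\theta_0\in B_D$ and $i=D$ works. Grouping the four terms of $\Delta$ the other way, we also find $j$ such that the last step is a $j$-step and $N_j(\theta)\ge T_j$.

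Trajectories of length zero contribute $|B_D|$ to the mass. Those of length one are $j$-steps with $T_j=1$, which forces $j\le2D+C$. By Lemma 3.3 they contribute at most $C^{1+D}$.

For length at least two, fix $i$, $j$, the first step and the last step. The trajectory between these two steps has $N_l\ge T_l-2$ for both $l=i$ and $l=j$. By (3.2), the total weight of such trajectories is at most
$$2g_*\min_{l\in\{i,j\}}(1+t_l)^{2-T_l}\le8g_*(1+t_i)^{-T_i/2}(1+t_j)^{-T_j/2}.$$
Summing over the two steps and then over $i,j$, we get a contribution of at most
$$8g_*R^2\Big(\sum_{j\ge0}C^{1+j}(1+t_j)^{-T_j/2}\Big)^2.$$
In the inner sum, the terms with $j<4D$ total at most $C_1^{1+D}$ for some constant $C_1$. For $j\ge4D$ we have $T_j\ge\varepsilon b^{j/4}$. Since $t_j$ decays only polynomially, these terms have a finite sum, bounded independently of $D$. ∎

## 4. Growth for Green functions

Write $\omega(r)=\log H(r)$. Let $(Y_n)$ be the $\mu$-random walk started at $e$. As in [DWY1, DWY2], consider the Poincaré series
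$$\Theta(r,s)=\sum_x\mathrm e^{-s|x|}G_r(e,x)=\sum_nr^n\,\mathbb E\,\mathrm e^{-s|Y_n|}.$$
Its abscissa of convergence in $s$ is $\omega(r)$.

**Theorem 4.1.** *For every admissible $\mu$, we have $\bar H>1$ on $(1,R]$. If $\mu$ is symmetric, then $\omega$ is continuous and strictly increasing on $[1,R]$, with $\omega(1)=0$ and $\omega(R)\le v/2$.*

The value $\omega(1)=0$ and the continuity for $r<R$ are already in [DWY2]. We start with a lemma that will also be used in §5.

**Lemma 4.2.** *Let $\mu$ be admissible and $0<s<\log\bar H(r)$. There are $N,m\ge1$ such that*
$$\sum_{x\in\mathcal M\cap\mathbb S_N}\min\{1,r^mP^m(e,x)\}>\mathrm e^{sN}.\tag{4.1}$$
*Conversely, (4.1) implies $\log\bar H(r)\ge s$.*

*Proof.* Recall that $\Gamma=B_{K'}\mathcal MB_{K'}$. By Harnack's inequality, restricting the sums that define $\bar H(r)$ to $\mathcal M$ does not change its value. Hence there are $n,T\ge1$ with
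$$W_0:=\sum_{x\in\mathcal M\cap\mathbb S_n}\min\{1,F_r^T(e,x)\}>\mathrm e^{sn},$$
where $F_r^T$ counts only the trajectories of length at most $T$.

Let $x=x_1\cdots x_k$ with $x_i\in\mathcal M\cap\mathbb S_n$. Concatenating trajectories gives $\prod_iF^T_r(e,x_i)\le\sum_{m=1}^{kT}r^mP^m(e,x)$. Therefore
$$\prod_{i=1}^k\min\{1,F_r^T(e,x_i)\}\le\sum_{m=1}^{kT}\min\{1,r^mP^m(e,x)\}.$$
Sum over $x_1,\dots,x_k$. For $N=kn$ and some $m$, the left side of (4.1) is at least $W_0^k/(kT)$. This exceeds $\mathrm e^{sN}$ when $k$ is large.

For the converse, take $k$-fold products in (4.1) and use $P^{km}(e,x_1\cdots x_k)\ge\prod_iP^m(e,x_i)$. ∎

*Proof of Theorem 4.1.* For $s\ge0$ the sequence $\mathbb E\,\mathrm e^{-s|Y_n|}$ is supermultiplicative. So $\mathcal L(s)=\lim\frac1n\log\mathbb E\,\mathrm e^{-s|Y_n|}$ exists and is at least $\log\mathbb E\,\mathrm e^{-s|Y_1|}$. The function $\mathcal L$ is convex and nonincreasing, with $\mathcal L(0)=0$. By the lower bound it is continuous at $0$, hence on $[0,\infty)$. It follows that $H(r)>1$ for $r>1$.

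By nonamenability, the spectral radius of $P$ on $\ell^2(\Gamma)$ is less than one. For $r$ near $1$ the function $G_r$ is therefore bounded, and $\bar H(r)=H(r)$. Since $\bar H$ is nondecreasing, the first claim follows.

Let $\mu$ be symmetric. Clearly $\mathcal L\ge\log\rho$. By Cauchy–Schwarz, $\mathbb E\,\mathrm e^{-s|Y_n|}\le\rho^n(\sum_x\mathrm e^{-2s|x|})^{1/2}$, so $\mathcal L(s)=\log\rho$ for $s>v/2$. Let $s_*\in(0,v/2]$ be the first point where $\mathcal L=\log\rho$. By convexity, $\mathcal L$ is strictly decreasing on $[0,s_*]$.

For $1\le r<R$, the number $\omega(r)$ is thus the unique solution of $\mathcal L(s)=-\log r$. It increases continuously and strictly from $0$ towards $s_*$. Finally, (4.1) is an open condition in $r$. By Lemma 4.2, $\omega$ is left continuous at $R$, and so $\omega(R)=s_*$. ∎

The next lemma allows us to sum (3.1) against exponential weights.

**Lemma 4.3.** *Assume (FM) and fix $s_0>0$. For $r\in[1,R]$, $s\ge s_0$ and $p\in\Gamma$,*
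$$\sum_x\mathrm e^{-s|x|}G_r(p,x)\le C\,\Theta(r,s).\tag{4.2}$$
*If $s>\omega(r)>s_0$, then*
$$\Theta(r,s)\ge\frac c{s-\omega(r)}.\tag{4.3}$$
*The constants do not depend on $r$, $s$ or $p$.*

*Proof.* Let $\Theta_N(p)=\sum_{x\in B_N}\mathrm e^{-s|x|}G_r(p,x)$ and $\Theta_N^*=\sup_p\Theta_N(p)<\infty$. Fix an integer $\ell$. Write each $x$ with $|x|\ge\ell$ as $x=yz$, where $|y|=\ell$ and $|z|=|x|-\ell$. By (2.1), either $(e|p)_y\le\delta$ or $(p|x)_y\le\delta$.

In the first case $y$ is within $5\delta$ of $[e,p]$. This leaves at most $C_0$ choices of $y$, with $C_0$ independent of $\ell$ and $p$. Each choice contributes at most $\mathrm e^{-s\ell}\Theta_N(y^{-1}p)$.

In the second case, Theorem 3.1 gives $G_r(p,x)\le g_*\sum_{p',q}\beta_\delta(p',q)G_r(q,z)$. Altogether,
$$\Theta_N^*\le g_*|B_\ell|+C_0\mathrm e^{-s_0\ell}\Theta_N^*+g_*|\mathbb S_\ell|\sum_{p',q}\beta_\delta(p',q)\Theta_N(q).$$
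Choose $\ell$ so that the second term is at most $\Theta_N^*/4$. Then choose $K$ so that the part $|q|>K$ of the third term is at most $\Theta_N^*/4$. By Harnack's inequality and $\Theta_N(e)\ge1$, the rest is at most $C\Theta_N(e)$. Hence $\Theta_N^*\le C\Theta_N(e)$. Letting $N\to\infty$ gives (4.2).

Each $z\in\Gamma$ can be written in at least $|z|+1$ ways as $x^{-1}y$ with $(x|y)=0$. So Theorem 3.1 gives
$$-\partial_s\Theta_N(e)\le\sum_{\substack{x,y\in B_N\\(x|y)=0}}\mathrm e^{-s|x|-s|y|}G_r(x,y)\le\sum_{p,q}\beta_0(p,q)\Theta_N(p)\Theta_N(q)\le C\Theta_N(e)^2.$$
Thus $1/\Theta_N(e)$ is $C$-Lipschitz in $s\ge s_0$, and so is its limit $1/\Theta(r,s)$. The limit vanishes on $[s_0,\omega(r))$, which proves (4.3). ∎

## 5. Volume growth rate for BRW

In this section $\mu$ is any admissible probability and $\lambda\in(1,R]$.

**Theorem 5.1.** *Almost surely, $M_n^{1/n}\to\bar H(\lambda)$.*

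By (2.7), Markov's inequality and the Borel–Cantelli lemma, $\limsup M_n^{1/n}\le\bar H(\lambda)$ almost surely. We turn to the lower bound.

### 5.1. An embedded process and its second moment

Fix $0<s<\log\bar H(\lambda)$. Take $N$ and $m$ from Lemma 4.2, and put $\mathcal A=\mathcal M\cap\mathbb S_N$.

Among the particles of generation $m$, retain only those in $\mathcal A$, and only the first $K$ at each site. Then thin independently at those sites where the mean number of retained particles exceeds $1$, so that it becomes $1$. Let $n_x\le1$ be the resulting mean at $x$. By (4.1), for large $K$,
$$W:=\sum_{x\in\mathcal A}n_x>\mathrm e^{sN}.$$

Repeat this selection from each retained particle, relative to its position. Let $\zeta_k(y)$ be the number of particles retained at stage $k$ at the site $y\in\mathcal A^k\subset\mathbb S_{kN}$. The totals $\zeta_k=\sum_y\zeta_k(y)$ form a Galton–Watson process with bounded offspring and mean $W>1$. So $W^{-k}\zeta_k$ converges almost surely and in $L^2$, and the limit is positive with positive probability. When it is positive, we say that the construction *succeeds*.

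**Lemma 5.2.** $\ \mathbb E\sum_y\zeta_k(y)^2\le(1+Kk)W^k$.

*Proof.* The sum counts ordered pairs of stage-$k$ particles at the same site. The diagonal pairs contribute $W^k$. Consider two distinct particles at the same site, whose last common retained ancestor is at stage $j<k$. Since a product determines its factors, they have the same increments in $\mathcal A$ at all stages. The expected number of such pairs is therefore at most
$$W^j\cdot KW\cdot\Big(\sum_xn_x^2\Big)^{k-j-1}\le KW^k.\qquad∎$$

The construction can be started from any particle, and the constructions started from different particles of one generation are independent. The generation sizes tend to infinity. Hence *almost surely the construction succeeds from some particle.*

### 5.2. Proof of Theorem 5.1

Consider the construction started from a given particle, and condition on its position $z$. By Lemma 5.2 and Borel–Cantelli, $\sum_y\zeta_k(y)^2\le k^3W^k$ for large $k$. By Cauchy–Schwarz, the number of sites $zy$ occupied at stage $k$ is at least $\zeta_k^2/\sum_y\zeta_k(y)^2$. On success, this is at least $\mathrm e^{skN}$ for large $k$.

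Given a large $n$, let $k=\lfloor(n-|z|)/N\rfloor$. For $y\in\mathcal A^k$ we have $|zy|\le n$. Prolong the path of $\mathcal C$ that spells $y$. If the added part spells $t$, then $|zyt|\ge kN+|t|-|z|$. So we can choose $t=t(y)$ with $|t|\le N+2|z|$ and $|zyt|=n$. The map $y\mapsto yt(y)$ has bounded multiplicity.

Condition on the process up to stage $k$, and pick one particle at each occupied site $zy$. Follow one line of descent from each of them. These lines are independent random walks, and each visits its target $zyt(y)$ with probability at least $c(z)>0$. By Chebyshev's inequality and Borel–Cantelli, almost surely on success, $M_n\ge c'(z)\mathrm e^{sn}$ for all large $n$. Let $s\uparrow\log\bar H(\lambda)$ along a sequence. ∎

## 6. Hausdorff dimension of limit set

The two bounds below, together with Theorems 4.1 and 5.1, prove Theorems 1.1 and 1.2(i). At $\lambda=1$ only the upper bound is needed, since $H(1)=1$.

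### 6.1. Proof for upper bound

Assume (FM), and let $\lambda\in[1,R]$ and $s>\omega(\lambda)$. Let $\widehat{\mathcal P}$ be the union of all geodesics from $e$ to points of $\mathcal P$.

Suppose $x\in\widehat{\mathcal P}$. By Lemma 3.4, some ancestral trajectory becomes central for $D=0$ after translation by $x^{-1}$. By (3.3), the translated trajectory contains a subtrajectory with $\Delta\ne0$. Count the particles whose translated ancestral trajectory ends with such a subtrajectory. The many-to-one formula and (3.4) give
$$\mathbb P(x\in\widehat{\mathcal P})\le\sum_{p,q}G_\lambda(e,xp)\,\beta_0(p,q).$$
By symmetry $G_\lambda(e,xp)=G_\lambda(p,x^{-1})$. So (4.2) yields
$$\mathbb E\sum_{x\in\widehat{\mathcal P}}\mathrm e^{-s|x|}\le C\,\Theta(\lambda,s)<\infty.$$
Hence $|\widehat{\mathcal P}\cap\mathbb S_n|=O(\mathrm e^{sn})$ almost surely.

Every $\xi\in\Lambda$ is a limit of points $y_i\in\mathcal P$. Along a subsequence, the geodesics $[e,y_i]$ pass through a single point $x\in\widehat{\mathcal P}\cap\mathbb S_n$. For a given $x$, the boundary points obtained in this way form a set of $d_a$-diameter at most $Ca^{-n}$. Thus $\Lambda$ is covered by $O(\mathrm e^{sn})$ such sets, and its upper box dimension is at most $s/\log a$. Let $s\downarrow\omega(\lambda)$. ∎

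### 6.2. Proof for lower bound

Let $\mu$ be admissible and $\lambda\in(1,R]$. We use the construction of §5.1. Each element of $\Gamma$ acts on $(\partial\Gamma,d_a)$ as a bi-Lipschitz map. It is therefore enough to prove that $\dim_H\Lambda\ge s/\log a$ almost surely when the construction succeeds from the initial particle.

For a retained particle $u$, let $\mathcal W_u$ be the martingale limit of its own line of retained descendants. Define a measure $\mathfrak m$ on $\mathcal A^{\mathbb N}$ by giving the cylinder of $y\in\mathcal A^k$ the mass
$$\mathfrak m[y]=W^{-k}\sum_u\mathcal W_u,$$
where $u$ ranges over the stage-$k$ particles at $y$. This measure is nonzero on success. Given the first $k$ stages, the $\mathcal W_u$ have a common finite second moment. So Lemma 5.2 gives
$$\mathbb E\sum_{y\in\mathcal A^k}\mathfrak m[y]^2\le C(1+k)W^{-k}.$$

Every sequence in $\mathcal A^{\mathbb N}$ spells a geodesic ray. The image $\bar{\mathfrak m}$ of $\mathfrak m$ under the endpoint map is carried by $\Lambda$. If two endpoints satisfy $(\xi|\xi')\ge kN$, then the points of the two rays on $\mathbb S_{kN}$ are within a bounded distance of each other. Consequently
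$$\bar{\mathfrak m}\otimes\bar{\mathfrak m}\{(\xi|\xi')\ge kN\}\le C\sum_{y\in\mathcal A^k}\mathfrak m[y]^2.$$
It follows that
$$\mathbb E\iint d_a(\xi,\xi')^{-s/\log a}\,\mathrm d\bar{\mathfrak m}\,\mathrm d\bar{\mathfrak m}\le C\sum_k(1+k)\,\mathrm e^{skN}W^{-k}<\infty.$$
Frostman's energy criterion completes the proof. ∎

## 7. Critical exponent

We assume (FM), except in §7.5. For $r<R$ put $I_k(r)=G_r^k(e,e)$, where $G_r^k$ is the operator power. Put also
$$\eta(r)=I_2(r)=\sum_xG_r(e,x)^2.$$
We first find the asymptotics of $\eta$, and then compare $\omega$ with the integral of $\eta$.

### 7.1. Divergence at the spectral radius

**Lemma 7.1.** *We have $\eta(r)\to\infty$ as $r\uparrow R$. Moreover, $\limsup_n\frac1n\sum_{x\in B_n}G_R(e,x)^2>0$.*

*Proof.* Let $(y|z)=0$ and $D=\delta\lceil\log_2k\rceil$. By (2.2), every chain $y=y_0,\dots,y_k=z$ has an index $i$ with $(y_{i-1}|y_i)\le D$. Applying Theorem 3.1 to that link gives
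$$G_r^k(y,z)\le\sum_{i=1}^k\sum_{p,q}\beta_D(p,q)\,G_r^i(y,p)\,G_r^{k+1-i}(q,z).$$
Take the $\ell^2$ norm over the pairs with $(y|z)=0$, using Minkowski's inequality. Each $x$ equals $y^{-1}z$ for at least $|x|+1$ such pairs. Also $I_{2i}I_{2k+2-2i}\le I_2I_{2k}$, by log-convexity of moments. Since the mass of $\beta_D$ is at most $Ck^C$, we obtain
$$\sum_x(1+|x|)\,G_r^k(e,x)^2\le Ck^C\eta\,I_{2k}.$$
Without the factor $1+|x|$, the sum equals $I_{2k}$. So Markov's inequality gives
$$I_{2k}\le2\sum_{|x|\le Ck^C\eta}G_r^k(e,x)^2.\tag{7.1}$$

Now $G_r^k(e,x)=\langle f,L_xf\rangle$, where $f=G_r^{k/2}\delta_e$ and $\|f\|_2^2=I_k$. By (2.6),
$$I_{2k}\le Ck^C\eta^\kappa I_k^2.$$
Iterate this along $k=1,2,4,\dots$, starting from $I_1\le g_*$. It gives $\lim_kI_k^{1/k}\le C\eta^\kappa$.

By Pringsheim's theorem, $\rho$ is the top of the support of the spectral measure of $P$ at $\delta_e$. Hence $\lim_kI_k^{1/k}=(1-r\rho)^{-1}$, and $\eta(r)\to\infty$. Finally, (7.1) with $k=1$ gives $\sum_{|x|\le C\eta(r)}G_R(e,x)^2\ge\eta(r)/2$, which proves the second claim. ∎

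### 7.2. Convergence of boundary measures

We will use the following observation twice.

**(U)** *Let $\mathcal K$ be the cone of nonnegative solutions of a homogeneous linear system. Suppose that $0\ne\tau\in\mathcal K$, and that every nonzero element of $\mathcal K$ dominates a positive multiple of $\tau$. Then $\mathcal K$ consists of the multiples of $\tau$.*

Indeed, given $\sigma\in\mathcal K$, take the largest $t$ with $\sigma\ge t\tau$. Then $\sigma-t\tau\in\mathcal K$, and it must vanish by the maximality of $t$.

For $p,q\in\Gamma$ and $r<R$, define a measure on $\bar\Gamma$ by
$$\sigma^r_{pq}=\frac1{\eta(r)}\sum_xG_r(p,x)G_r(q,x)\,\delta_x.$$
Its mass is at most $1$, with equality when $p=q$.

**Lemma 7.2.** *As $r\uparrow R$, each $\sigma^r_{pq}$ converges weakly to a measure $\sigma_{pq}$ whose support is $\partial\Gamma$.*

*Proof.* Let $\mathcal K$ be the cone of families $(\sigma_{pq})_{p,q\in\Gamma}$ of finite measures on $\partial\Gamma$ which are $R$-harmonic in $p$ and in $q$, and which satisfy $x_*\sigma_{pq}=\sigma_{xp,xq}$ for all $x\in\Gamma$.

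Every limit point of $\sigma^r$ is a nonzero element of $\mathcal K$. It gives no mass to $\Gamma$, because $\eta\to\infty$. Its harmonicity follows by dominated convergence from
$$\sigma^r_{pq}-r\sum_g\mu(g)\sigma^r_{pg,q}=\eta(r)^{-1}G_r(q,p)\,\delta_p.$$

Let $0\ne\sigma\in\mathcal K$. By (2.5), all the $\sigma_{pq}$ have the same support. This support is nonempty and invariant, so it is $\partial\Gamma$. Define the shadow
$$\mho(x)=x\cdot\{\xi\in\partial\Gamma:\varrho(x^{-1},\xi)>\varepsilon_0\}.$$
By (C3), $\sigma_{xx}(\mho(x))\ge\min_i\sigma_{ee}(U_i)>0$.

If $\xi\in\mho(x)$, then $(e|\xi)_x\le C$, so $x$ is within a bounded distance of any ray from $e$ to $\xi$. Hence $\varrho(x,\xi)\le Cb^{-|x|}$, and the shadows of the points of one sphere have bounded overlap. Apply (2.5) in both variables. For continuous $f\ge0$ on $\bar\Gamma$ and every $n$, we get
$$\sigma_{pq}(f)\ge c_\sigma\sum_{x\in\mathbb S_n}G_R(p,x)G_R(q,x)\inf_{\mho(x)}f,\tag{7.2}$$
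where $c_\sigma>0$ depends only on $\sigma$. Since $\mathcal K\ne\{0\}$, this shows in particular that
$$\sup_n\sum_{x\in\mathbb S_n}G_R(e,x)^2<\infty.\tag{7.3}$$
(This bound is obtained differently in [G1, Lemma 2.5].)

Put $\tau^n_{pq}=\frac1n\sum_{x\in B_n}G_R(p,x)G_R(q,x)\delta_x$. On $B_n$ the distance to $p$ takes at most $2n+1$ values. By (7.3) and Cauchy–Schwarz, the masses of $\tau^n_{pq}$ are bounded uniformly in $n$, $p$ and $q$. By Lemma 7.1, some subsequence converges to a family $\tau\ne0$, which is carried by $\partial\Gamma$.

The family $\tau$ is harmonic, by the same argument as above. It is equivariant, because by (7.3) replacing $B_n$ by a fixed translate $yB_n$ changes $\tau^n_{pq}$ by $O(1/n)$. So $\tau\in\mathcal K$.

Average (7.2) over $n$ and use the uniform continuity of $f$. This gives $\sigma\ge c_\sigma\tau$. By (U), $\mathcal K$ is a ray. The normalization $\sigma_{ee}(\partial\Gamma)=1$ then determines the limit point. ∎

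### 7.3. The local limit theorem

Choose an integer $D_0\ge\delta+1$ such that $\varrho(x,y)>\varepsilon_0$ implies $(x|y)\le D_0$. Put $D=D_0+2\delta$ and $K=2D+2\delta$. From now on $\Pi_r$ is the kernel of Theorem 3.1 for this $D$.

By (2.1), the subsets $\{(x|y)\le D_0\}$ and $\{(x|y)>D\}$ of $\Gamma^2$ have disjoint closures in $\bar\Gamma^2$. Take a continuous $\psi:\bar\Gamma^2\to[0,1]$ equal to $1$ on the first and to $0$ on the second. Then $\psi(x,y)=1$ whenever $\varrho(x,y)>\varepsilon_0$. For $w\in\Gamma$ let
$$\Psi_w(x,y,z)=\psi(w^{-1}x,w^{-1}y)\,\psi(w^{-1}y,w^{-1}z)\,\psi(w^{-1}z,w^{-1}x).$$
On $\Gamma^3$, this function equals $1$ when $w$ is a $D_0$-center, and vanishes unless $w$ is a $D$-center.

**Proposition 7.3.** *There is $C>0$ such that $\eta(r)\sim C(R-r)^{-1/2}$ as $r\uparrow R$.*

*Proof.* The function $\chi=\Psi_e/\max\{1,\sum_{w\in B_K}\Psi_w\}$ is continuous on $\bar\Gamma^3$. By (C1) and (C2), it equals $\Psi_e/\sum_{w\in\Gamma}\Psi_w$ on $\Gamma^3$. Thus its translates sum to $1$ on $\Gamma^3$, and invariance gives
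$$I_3(r)=\sum_{x,y,z}\chi(x,y,z)\,G_r(x,y)G_r(y,z)G_r(z,x).\tag{7.4}$$
Where $\chi\ne0$, formula (3.1) with $w=e$ applies to all three factors. Hence
$$\frac{I_3(r)}{\eta(r)^3}=\sum_{p_i,q_i}\ \prod_{i=1}^3\Pi_r(p_i,q_i)\int\chi\;\mathrm d\big(\sigma^r_{q_3p_1}\otimes\sigma^r_{q_1p_2}\otimes\sigma^r_{q_2p_3}\big).$$
Each term converges by Lemma 7.2 and is dominated by $\prod_i\beta_D(p_i,q_i)$. So the ratio has a finite limit $A_0$.

Applying (2.4) in (7.4) gives $A_0\ge g_*^{-3}\int\chi\,\mathrm d\sigma_{ee}^{\otimes3}$. This is positive, because $\chi\ge1/|B_K|$ on $U_1\times U_2\times U_3$.

By the spectral theorem, $(rG_r)'=G_r^2$ and $(r^2\eta)'=2rI_3$. Therefore
$$\big((r^2\eta)^{-2}\big)'=-4r^{-5}\,I_3/\eta^3\longrightarrow-4R^{-5}A_0.$$
Since $\eta\to\infty$, integration from $r$ to $R$ finishes the proof. ∎

*Proof of Theorem 1.3.* We use the Tauberian argument of [GL]. Suppose first that the walk is aperiodic, so that $t=P^k(e,e)>0$ for some odd $k$. The operator $P^k-tI$ has nonnegative entries, so its norm is $\rho^k-t$. Hence $-\rho$ is not in the spectrum of $P$.

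Let $f=\delta_x+\delta_y$ and $\phi=\sigma_{xy}(\partial\Gamma)>0$. Then
$$\sum_n(n+1)r^n\langle f,P^nf\rangle=\langle f,G_r^2f\rangle\sim2(1+\phi)\,\eta(r).$$
By the spectral theorem, $\rho^{-n}\langle f,P^nf\rangle$ is a nonnegative nonincreasing sequence plus an exponentially small error. Karamata's theorem, Proposition 7.3 and this monotonicity give
$$\langle f,P^nf\rangle\sim2(1+\phi)\,c_1\rho^nn^{-3/2},$$
with $c_1>0$ independent of $x$ and $y$. The case $x=y$ gives $P^n(x,x)\sim c_1\rho^nn^{-3/2}$. Subtracting the diagonal terms gives $P^n(x,y)\sim\phi\,c_1\rho^nn^{-3/2}$.

If the period is two, apply this result to $\mu*\mu$ on the subgroup of index two that it generates. Odd times follow from $P^{2n+1}(x,y)=\sum_g\mu(g)P^{2n}(xg,y)$ by dominated convergence, since $P^{2n}(xg,y)\le P^{2n}(e,e)$. ∎

### 7.4. Critical exponent for $H(\lambda)$

Put $\omega_*=\omega(R)>0$. In this subsection, limits are taken as $(r,s)\to(R,\omega_*)$ with $r\le R$ and $s>\omega(r)$. Define
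$$Z=Z(r,s)=\sum_\gamma\mathrm e^{-s|\gamma|}G_r(e,\bar\gamma),$$
where $\gamma$ ranges over the finite paths of $\mathcal C$. By Lemma 2.1 and Harnack's inequality, $c\,\Theta\le Z\le C\,\Theta$ near $(R,\omega_*)$. By (4.3) and the continuity of $\omega$,
$$Z(r,s)\ge\frac c{s-\omega(r)}\longrightarrow\infty.\tag{7.5}$$

For $u\in V$, let $\Omega_u^+$ be the compact space of finite and infinite paths of $\mathcal C$ starting at $u$. Let $\Omega_u^-$ be the same space for the graph with reversed edges and inverted labels. The map $\gamma\mapsto\bar\gamma$ extends to a continuous map $\Omega_u^\pm\to\bar\Gamma$. Define measures, depending on $(r,s)$, by
$$\pi^\pm_{u,p}=\frac1Z\sum_{\gamma\in\Omega_u^\pm\text{ finite}}\mathrm e^{-s|\gamma|}G_r(p,\bar\gamma)\,\delta_\gamma.$$

**Lemma 7.4.** *Near $(R,\omega_*)$, the masses of the measures $\pi^\pm_{u,p}$ are bounded uniformly in $u$, $p$, $r$ and $s$. Each of these measures converges weakly to a nonzero limit.*

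*Proof.* In either graph, an element of $\Gamma$ is spelled by at most $|V|$ paths. So the bound follows from (4.2). The two graphs give the same $Z$, since $G_r$ is symmetric. We treat the sign $+$; the other case is identical.

Let $k_{r,s}(u,p)$ be the mass of $\pi^+_{u,p}$. Then $\sum_uk_{r,s}(u,e)=1$. Let $\mathcal K$ be the cone of functions $k\ge0$ on $V\times\Gamma$ which are $R$-harmonic in $p$ and satisfy
$$k(u,p)=\mathrm e^{-\omega_*}\sum_{u\xrightarrow{\,t\,}u'}k(u',t^{-1}p),\tag{7.6}$$
where the sum is over the edges leaving $u$ and $t$ is the label. The function $k_{r,s}$ satisfies these equations, with $(r,s)$ in place of $(R,\omega_*)$, up to errors $O(1/Z)$. By (7.5) and dominated convergence, its limit points are nonzero elements of $\mathcal K$.

Let $0\ne k\in\mathcal K$. By (2.5), (7.6) and strong connectivity, $k$ is positive everywhere. Iterate (7.6) $n$ times and apply (2.5). This gives
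$$k(u,p)\ge c_k\,\mathrm e^{-\omega_*n}\sum_{\gamma\in\Omega_u^+,\ |\gamma|=n}G_R(p,\bar\gamma).$$
Multiply by $\mathrm e^{-(s-\omega_*)n}$ and sum over $n$. By (7.5), for $s>\omega_*$ near $\omega_*$,
$$k\ge c_k\big(1-\mathrm e^{-(s-\omega_*)}\big)Z(R,s)\,k_{R,s}\ge c_k'\,k_{R,s}.$$
So (U) applies, with $\tau$ any fixed limit point of $k_{R,s}$. Hence $k_{r,s}$ converges to a positive function.

Finally, let $\gamma$ be a finite path from $u$ to $u'$. The set of paths extending $\gamma$ has $\pi^+_{u,p}$-mass $\mathrm e^{-s|\gamma|}k_{r,s}(u',\bar\gamma^{-1}p)$, which converges. The indicators of these sets span a dense subspace of $C(\Omega_u^+)$. ∎

*Proof of Theorem 1.2(ii).* A path of $\mathcal C$ with a marked position is the same as a vertex $u$ together with finite paths $\gamma^-\in\Omega_u^-$ and $\gamma^+\in\Omega_u^+$. Translate the corresponding geodesic so that the mark is at $e$. Its endpoints are then $x=\bar\gamma^-$ and $y=\bar\gamma^+$, and $(x|y)=0$.

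*The derivative in $s$.* The quantity $Z-\partial_sZ$ counts each path once for each marked position. By (3.1),
$$\frac{Z-\partial_sZ}{Z^2}=\sum_u\sum_{p,q}\Pi_r(p,q)\,\pi^-_{u,p}(\Omega_u^-)\,\pi^+_{u,q}(\Omega_u^+).$$
By Lemma 7.4 and dominated convergence, this has a finite limit $A_1$. By (2.4), the left side is at least $g_*^{-1}\sum_u\pi^-_{u,e}(\Omega_u^-)\pi^+_{u,e}(\Omega_u^+)$, so $A_1>0$. Since $Z\to\infty$,
$$\partial_s(1/Z)\longrightarrow A_1.\tag{7.7}$$

*The derivative in $r$.* Let $r<R$ and $s>\omega_*$. The power series $Z(\cdot,s)$ converges at $R$, so termwise differentiation gives
$$\partial_r(rZ)=\sum_\gamma\mathrm e^{-s|\gamma|}\sum_zG_r(e,z)G_r(z,\bar\gamma).$$
Define
$$\chi_u(\gamma^-,\gamma^+,z)=\frac{\Psi_e(x,y,z)}{\max\{1,\sum_w\Psi_w(x,y,z)\}},$$
where $w$ ranges over the vertices of the translated geodesic that lie in $B_K$. This set of vertices is locally constant in $(\gamma^-,\gamma^+)$. Hence $\chi_u$ is continuous on $\Omega_u^-\times\Omega_u^+\times\bar\Gamma$.

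For a fixed finite path and a fixed point $z$, translated together, (C1) and (C2) show that these weights sum to $1$ over the marked positions. Therefore
$$\partial_r(rZ)=\sum_u\sum_{\gamma^-,\gamma^+}\mathrm e^{-s|\gamma^-|-s|\gamma^+|}\sum_z\chi_u(\gamma^-,\gamma^+,z)\,G_r(x,z)G_r(z,y).\tag{7.8}$$
Where $\chi_u\ne0$, both Green functions factorize at $e$. So
$$\frac{\partial_r(rZ)}{\eta Z^2}=\sum_u\sum_{p,q,p',q'}\Pi_r(p,q)\,\Pi_r(p',q')\int\chi_u\;\mathrm d\big(\pi^-_{u,p}\otimes\pi^+_{u,q'}\otimes\sigma^r_{qp'}\big).$$
By Lemmas 7.2 and 7.4 and dominated convergence, this has a finite limit $A_2$.

By (2.4) and (7.8), the left side is at least $g_*^{-2}\sum_u\int\chi_u\,\mathrm d(\pi^-_{u,e}\otimes\pi^+_{u,e}\otimes\sigma^r_{ee})$. For every pair $(\gamma^-,\gamma^+)$, finite or infinite, we have $\psi(x,y)=1$. By (C3), $\chi_u\ge1/|B_K|$ for all $z$ in one of the sets $U_i$. Hence $A_2>0$, and
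$$-\partial_r(1/Z)\sim\frac{A_2}R\,\eta(r).\tag{7.9}$$

*Conclusion.* By (7.5), $1/Z(r,s)\to0$ as $s\downarrow\omega(r)$. For $s>\omega_*$, integrating (7.7) and (7.9) gives
$$\frac1{Z(r,s)}=(A_1+o(1))\,(s-\omega(r)),\qquad\frac1{Z(r,s)}-\frac1{Z(R,s)}=\Big(\frac{A_2}R+o(1)\Big)\int_r^R\eta(t)\,\mathrm dt.$$
Let $s\downarrow\omega_*$, so that $1/Z(R,s)\to0$. By Proposition 7.3,
$$\omega(R)-\omega(r)\sim\frac{A_2}{RA_1}\int_r^R\eta(t)\,\mathrm dt\sim C\sqrt{R-r}.$$
Since $H=\mathrm e^\omega$, the theorem follows. ∎

### 7.5. Failure for heavier tails

The following example adapts Cartwright's construction on $\mathbb Z^d*\mathbb Z^d$ [Car], with heavy tails in place of high dimension. Exponent $1$ on free products also appears in [CGM].

**Proposition 7.5.** *Let $0<\alpha<1/2$. On the free group $\langle s_1,s_2\rangle$ there is an admissible symmetric $\mu$ with $\sum_x|x|^\alpha\mu(x)<\infty$ and $H(R)-H(r)=O(R-r)$.*

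*Proof.* Take $\alpha<\alpha'<1/2$. Let $\mu_0$ be the law on $\mathbb Z$ with characteristic function $\varphi(t)=\exp(-\ell\,|\sin(t/2)|^{\alpha'})$. It is the law of a continuous-time simple random walk at an independent positive stable time of index $\alpha'/2$. So it is symmetric, has full support, and has a finite moment of order $\alpha$.

Put $h_k(z)=\sum_nz^n\mu_0^{*n}(k)$. Then
$$(zh_0)'(1)=\frac1{2\pi}\int_{-\pi}^\pi(1-\varphi(t))^{-2}\,\mathrm dt.$$
This is finite and tends to $1$ as $\ell\to\infty$. Fix $\ell$ so that it is less than $2$. Let $\mu$ be the law of $s_i^k$, where $i$ is uniform in $\{1,2\}$ and $k$ is independent with law $\mu_0$.

For $r\le R$, let $J$ be the weight of the first-return loops at $e$ whose first step has $i=2$. Then $G_r(e,e)=(1-2J)^{-1}$. A trajectory that leaves $\langle s_1\rangle$ can come back only at the point where it left. Hence
$$G_r(e,s_1^k)=\frac{h_k(z)}{1-J},\qquad z=z(r)=\frac r{2(1-J)}.$$
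Finiteness of $G_r$ forces $z\le1$. Eliminating $J$ gives $r=2zh_0/(2h_0-1)$. The derivative of this expression in $z$ is
$$\frac{2\,\big(2h_0^2-(zh_0)'\big)}{(2h_0-1)^2},$$
which is bounded below by a positive constant on $[0,1]$. So $0\le z(R)-z(r)\le C(R-r)$.

Since $\varphi>0$, we have $h_k'\le h_0'(1)<\infty$ on $[0,1]$. As $F_r(e,s_1^k)=h_k(z)/h_0(z)$, it follows that $F_R(e,s_1^k)-F_r(e,s_1^k)\le C(R-r)$, uniformly in $k$.

The function $F_r(e,\cdot)$ is multiplicative over the syllables of a reduced word. Thus $\Theta(r,s)$ is finite exactly when
$$E(r,s):=\sum_{k\ne0}\mathrm e^{-s|k|}F_r(e,s_1^k)<1.$$
For $r>1$ we have $\omega(r)>0$, and hence $E(r,\omega(r))=1$. Therefore
$$1=E(R,\omega(R))\le E(r,\omega(R))+C(R-r)\le\mathrm e^{-(\omega(R)-\omega(r))}+C(R-r).$$
This gives $\omega(R)-\omega(r)=O(R-r)$. ∎
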